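\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{ipg}[thm]{}
\numberwithin{equation}{thm}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\newcommand{\oo}{\mathfrak{o}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Sub}{\mathsf{S}}
\newcommand{\CM}{\mathsf{CM}}
\newcommand{\stab}{\mathsf{stab}}
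\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\underline{\operatorname{Hom}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{od}}

\begin{document}

\title[Birkhoff's subgroup problem and N-stable categories]
{Birkhoff's subgroup problem and N-stable categories of uniserial rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{$N$-stable category, totally acyclic complex, monomorphism category, Birkhoff's problem, weighted projective line.}
\subjclass[2020]{16G50, 16G60, 18G35, 20K27.}

\begin{abstract}
Totally $N$-acyclic $N$-complexes over $\ZZ/p^n$ correspond to chains of subgroups of abelian groups killed by $p^n$. For $N=3$ their classification is Birkhoff's problem of 1935, which was known to be of finite type for $n\leq5$ and wild for $n\geq7$. We solve the remaining case $n=6$: the indecomposable objects are parametrized by vector bundles on the weighted projective line of type $(2,3,6)$ over $\FF_p$. We also prove, for all $N$ and $n$, that the classification over a commutative uniserial ring of length $n$ depends only on its quotient of length $\max\{1,\lfloor n/2-n/N\rfloor\}$. In particular, for $n\leq 11$, and thus well into the wild range, there is a bijection between isomorphism classes of subgroup embeddings and of invariant subspaces of nilpotent operators over $\FF_p$. It preserves types, lengths of homomorphism groups and the terms of almost split sequences.
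\end{abstract}

\maketitle

\section*{Introduction}
\noindent
{\bf In this paper}, $N\geq2$ and $n\geq1$ are integers, $\oo$ is a complete discrete valuation ring with uniformizer $\pi$ and residue field $k$, and $\Lambda=\oo/\pi^n$. By Cohen's structure theorem, every commutative local uniserial ring of length $n$ has this form. The main examples are $\ZZ/p^n$ and $k[z]/(z^n)$. The letter $\ell$ denotes length.

A totally acyclic complex of projective modules is determined up to homotopy by one of its cycle modules. For $N$-complexes, the cycle module is replaced by a chain of $N-1$ generalized cycles. This leads to a triangle equivalence
$$K^N_{\mathrm{tac}}(\mathsf{Prj}(A))\simeq\stab^N(\mathsf{GP}(A))$$
with the stable category of chains of admissible monomorphisms between Gorenstein projective modules. It is due to Brightbill and Miemietz \cite[Theorem 4.12]{BM} in the Gorenstein case and to Liang \cite[Theorem C]{Li} in general. The equivalence turns the description of totally $N$-acyclic complexes into a classification problem for chains of submodules. Our subject is that problem for $A=\Lambda$.

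Let $\Sub^N(\Lambda)$ be the category of chains
$$X=(0=X_0\subseteq X_1\subseteq\cdots\subseteq X_{N-1})$$
of finitely generated $\Lambda$-modules. The objects of $\Sub^3(\ZZ/p^n)$ are finite abelian groups killed by $p^n$ with a distinguished subgroup. The problem of classifying them goes back to Birkhoff \cite{Bi}, who found a one-parameter family of such pairs for $n=6$. Richman and Walker \cite{RW} determined the finitely many indecomposable pairs for $n\leq5$. Ringel and Schmidmeier \cite{RS06} proved that the problem is wild for $n\geq7$.

For $n=6$, Ringel and Schmidmeier \cite{RS08} classified the indecomposable objects over $k[z]/(z^6)$. Kussin, Lenzing and Meltzer \cite{KLM} then related the graded version of this problem to a weighted projective line. Both approaches use the grading of $k[z]/(z^6)$, which $\ZZ/p^6$ lacks. To our knowledge, the case of abelian groups has remained open; see the discussions in \cite{RS08,GKKP}. Our first result settles it; see Theorem \ref{thm:classification}.

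\begin{intthm}\label{thmA}
Assume that $1/N+1/n\geq1/2$. Let $\XX$ be the weighted projective line of type $(2,N,n)$ over $k$, and let $\vec z$ be the degree of its third coordinate. The isomorphism classes of indecomposable objects of $\Sub^N(\Lambda)$ are in bijection with the indecomposable vector bundles on $\XX$, taken up to isomorphism and twist by $\ZZ\vec z$, with $N+1$ classes of line bundles omitted.
\end{intthm}

The inequality describes exactly the range in which the problem over $k[z]/(z^n)$ is not wild; see Simson \cite{Si}. It includes the tubular cases $(N,n)=(3,6)$, $(4,4)$ and $(6,3)$.

In the wild range no list can be expected, but one can still ask whether subgroups of abelian groups behave like invariant subspaces of nilpotent operators. Gao, K\"ulshammer, Kvamme and Psaroudakis \cite{GKKP} proved this for $n\leq3$, and for all finite acyclic quivers. They used an equivalence of stable module categories that no longer exists when $n\geq4$. Our second result applies to all $N$ and $n$; see Theorem \ref{thm:comparison}. The \emph{type} of a chain $X$ is the family of partitions describing the modules $X_j/X_i$ for $0\leq i<j<N$.

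\begin{intthm}\label{thmB}
Let $\Lambda$ and $\Lambda'$ be commutative local uniserial rings of length $n$ whose quotients of length
$$e=\max\{1,\lfloor n/2-n/N\rfloor\}$$
are isomorphic. Then there is a bijection between the isomorphism classes of objects of $\Sub^N(\Lambda)$ and of $\Sub^N(\Lambda')$ which preserves direct sums, types, lengths of homomorphism groups and the terms of almost split sequences.
\end{intthm}

Thus, for $n\geq6$, Birkhoff's problem over $\ZZ/p^n$ depends only on $n$ and the ring $\ZZ/p^{\lfloor n/6\rfloor}$. One has $e=1$ precisely when $(N-2)(n-4)<8$, and in that case only the residue field matters. This covers $N=3$ with $n\leq11$, $N=4$ with $n\leq7$, and every $N$ with $n\leq4$.

\begin{equation*}
\ast\ \ \ast\ \ \ast
\end{equation*}
\noindent
Returning to $N$-complexes, let $K^N_{\mathrm{tac}}(\mathsf{prj}\,\Lambda)$ be the homotopy category of totally $N$-acyclic $N$-complexes of finitely generated projective $\Lambda$-modules. The next statement is contained in Theorem \ref{thm:N-complexes} and Remark \ref{rmk:not-equivalent}.

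\begin{intthm}\label{thmC}
If $(N-2)(n-4)<8$, then there is a bijection between the isomorphism classes of objects of
$$K^N_{\mathrm{tac}}(\mathsf{prj}\,\ZZ/p^n)\quad\text{and}\quad K^N_{\mathrm{tac}}(\mathsf{prj}\,\FF_p[z]/(z^n))$$
which preserves direct sums and the orders of all morphism groups. For $n\geq4$, the two categories are nevertheless not equivalent.
\end{intthm}

Some restriction on $N$ and $n$ is needed in order to compare $\ZZ/p^n$ with $\FF_p[z]/(z^n)$: Example \ref{exa:fails} gives a type that occurs over the first ring and not over the second. We do not know whether the number $e$ is optimal. In particular, we leave open whether these two rings can be compared for $N=3$ and $n\geq12$.

The proofs replace the missing grading by a filtration attached to each object. We first pass to Cohen--Macaulay modules over the surface $x^2=y^N-\pi^n$. This step is an ungraded version of the construction in \cite{KLM}, and it rests on matrix factorizations \cite{Ei,Kn}. We then show that each such module has a filtration whose associated sheaf on $\XX$ is semistable. The argument adapts the elementary modifications of Langton \cite{La}, in the form used by Chen and Sun \cite{CS} for tangent cones of reflexive sheaves. By Serre duality, a short truncation of this filtration determines the module, and such truncations depend only on $\oo/\pi^e$. Here the precedents are Kahn's classification of reflexive modules by restriction to an exceptional cycle \cite{Ka} and the comparison of close local fields \cite{De}. Finally, an Euler characteristic calculation recovers types and lengths of homomorphism groups from the truncation.

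\section{Preliminaries}
\noindent
This section describes chains by Cohen--Macaulay modules and fixes our conventions for sheaves on the weighted projective line.

\begin{ipg}
{\bf Chains.} A morphism $X\to Y$ in $\Sub^N(\Lambda)$ is a linear map $X_{N-1}\to Y_{N-1}$ that sends each $X_i$ into $Y_i$. With termwise exact sequences, $\Sub^N(\Lambda)$ is a Frobenius category. Its indecomposable projective-injective objects are the $N-1$ chains $(0=\cdots=0\subseteq\Lambda=\cdots=\Lambda)$; see \cite[Proposition 3.9 and Theorem 3.12]{BM}. The stable category is the $N$-stable category $\stab^N(\mathsf{mod}\,\Lambda)$, and its morphism groups are written $\sHom(X,Y)$.
\end{ipg}

\begin{setup}\label{setup:R}
Put
$$P=\oo[[y]],\qquad f=y^N-\pi^n,\qquad R=P[x]/(x^2-f).$$
These rings are graded by $\GG=\ZZ/2\times\ZZ/N$, with $\oo$ in degree $0$, $\deg x=(1,0)$ and $\deg y=(0,1)$. Let $\CM(R)$ be the category of graded $R$-modules that are finitely generated and free over $P$, with degree-preserving maps. Its endomorphism rings are module-finite over $\oo[[y^N]]$, so it is a Krull--Schmidt category. By Nakayama's lemma, each object has a homogeneous $P$-basis.

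We write $M=M_\ev\oplus M_\od$ for the decomposition given by the first factor of $\GG$. A graded free $R$-module is called \emph{negligible} if it has a basis with degrees in the set $\{(0,0)\}\cup(\{1\}\times\ZZ/N)$, which has $N+1$ elements.
\end{setup}

\begin{ipg}\label{Psi}
{\bf From modules to chains.} For $M\in\CM(R)$, set $L(M)=M_\ev/xM_\od$. This is a $\ZZ/N$-graded module over $P/(f)$, so it is finitely generated over $\oo$. Its projective dimension over $P$ is at most one, so it is free over $\oo$.

On a graded $P/(f)$-module $L$ that is finitely generated and free over $\oo$, multiplication by $y$ is injective. Identifying $L_i$ with $y^{N-1-i}L_i$ for $0\leq i<N$, we may regard such a module as a chain of $\oo$-lattices
\begin{equation}\label{eq:lattices}
L_0\subseteq L_1\subseteq\cdots\subseteq L_{N-1}\quad\text{with}\quad\pi^nL_{N-1}\subseteq L_0.
\end{equation}
Every chain \eqref{eq:lattices} arises in this way. Define $\Psi\colon\CM(R)\to\Sub^N(\Lambda)$ by $\Psi(M)_i=L(M)_i/L(M)_0$.
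\end{ipg}

\begin{prp}\label{prp:Psi}
The functor $\Psi$ is full and essentially surjective. For $M\in\CM(R)$ and $r=\rank_\oo L(M)_0$, there is an exact sequence
\begin{equation}\label{eq:approx}
0\to (xR)^r\to (R\otimes_PM_\od)\oplus R^r\xrightarrow{\ \rho\ }M.
\end{equation}
The cokernel of $\rho$ is $\Psi(M)_i$ in degree $(0,i)$ and is zero in odd degrees. A morphism $\varphi\colon V\to M$ satisfies $\Psi(\varphi)=0$ if and only if it factors through $\rho$.

Consequently, $\Psi$ induces a bijection from the non-negligible indecomposable objects of $\CM(R)$ to the indecomposable objects of $\Sub^N(\Lambda)$, up to isomorphism. Free modules correspond to projective chains.
\end{prp}

\begin{proof}
A module $L$ as in \eqref{eq:lattices} has a graded free resolution $0\to M_\od\to M_\ev\to L\to0$ over $P$. Let $x$ act on $M_\od$ by the inclusion and on $M_\ev$ by multiplication by $f$. This gives $M\in\CM(R)$ with $L(M)=L$. A map $L(V)\to L(M)$ lifts to these resolutions, and the lift is $R$-linear. Thus $L(-)$ is full and essentially surjective onto the category of chains \eqref{eq:lattices}.

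Given $X\in\Sub^N(\Lambda)$, choose a lattice $L_{N-1}$ mapping onto $X_{N-1}$, and let $L_i$ be the preimage of $X_i$. This is a chain \eqref{eq:lattices} with $L_i/L_0=X_i$. Any morphism in $\Sub^N(\Lambda)$ lifts to the largest lattices, and the lift respects preimages. Hence $\Psi$ is full and essentially surjective.

The natural map $R\otimes_PM_\od\to M$ is injective, with image $M_\od\oplus xM_\od$ and cokernel $L(M)$. Define $\rho$ on $R^r$ by lifting an $\oo$-basis of $L(M)_0$. The induced map $(R/xR)^r\to L(M)$ is an isomorphism onto the constant chain with value $L(M)_0$. This gives the kernel and the cokernel of $\rho$.

If $\Psi(\varphi)=0$, then $L(\varphi)$ takes values in that constant chain, which is $L(R^r)$. Since $L(-)$ is full, there is a map $\psi\colon V\to R^r$ with $L(\varphi-\rho\psi)=0$. Then $\varphi-\rho\psi$ takes values in $R\otimes_PM_\od$, so $\varphi$ factors through $\rho$. Conversely, the source of $\rho$ is negligible, and $\Psi$ vanishes on negligible modules.

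Thus $\Sub^N(\Lambda)$ is the quotient of $\CM(R)$ by the maps that factor through negligible modules. The bijection now follows from the Krull--Schmidt property. For $0<i<N$, the free module generated in degree $(0,i)$ is sent to the projective chain whose first nonzero term has index $i$.
\end{proof}

\begin{ipg}\label{sheaves}
{\bf The weighted projective line.} Grade the ring
$$B=k[x,y,z]/(x^2-y^N+z^n)$$
by $\GG\times\QQ$, giving $x$, $y$ and $z$ the degrees
$$\vec x=((1,0),1/2),\qquad \vec y=((0,1),1/N),\qquad \vec z=(0,1/n).$$
The rational component of a degree is called its \emph{weight}. The subgroup $\LL$ generated by these three elements has the defining relations $2\vec x=N\vec y=n\vec z$. It maps onto $\GG$ with kernel $\ZZ\vec z$.

Put $B_1=B[1/y]$, $B_2=B[1/z]$ and $B_{12}=B[1/yz]$. We refer to the indices $\alpha\in\{1,2,12\}$ as \emph{charts}. A \emph{sheaf} $F$ consists of finitely generated graded $B_\alpha$-modules $F_\alpha$, together with identifications of $F_{12}$ with the localizations of $F_1$ and $F_2$. Twists are defined by $F(l)_m=F_{l+m}$, and $F(w)$ means $F(0,w)$ for $w\in\QQ$. The sheaf given by $B$ is denoted $\cO$. The groups $H^0(F)$ and $H^1(F)$ are the kernel and cokernel of the difference map $F_1\oplus F_2\to F_{12}$ in degree zero.

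The sheaves with degrees in $\LL$ are the coherent sheaves on the weighted projective line $\XX$ of type $(2,N,n)$. An arbitrary sheaf splits according to the cosets of $\LL$, and each of the finitely many summands is a twist of a coherent sheaf on $\XX$.
\end{ipg}

\begin{ipg}\label{facts}
Applying the standard theory of $\XX$ to each coset gives the facts below. They are due to Geigle and Lenzing \cite{GL}; see \cite{CK} for weighted projective lines over an arbitrary field.
\begin{enumerate}
\item The homogeneous ideals of $B_1$ and $B_2$ are principal. Hence a torsion-free sheaf, called a \emph{vector bundle}, is graded free on each chart.
\item For a vector bundle $F$, the $B$-module $F_1\cap F_2$ is finitely generated, and $H^1(F(g,w))=0$ for $w\gg0$. For every sheaf $F'$, one has $\Ext^i(F,F')=H^i(\cH om(F,F'))$.
\item Rank and degree are additive. We normalize the slope $\mu=\deg/\rank$ so that $\mu(\cO)=0$ and $\mu(F(g,w))=\mu(F)+w$. Each vector bundle has a Harder--Narasimhan filtration, whose factors are semistable vector bundles of strictly decreasing slopes. If $F$ and $F'$ are semistable and $\mu(F)>\mu(F')$, then $\Hom(F,F')=0$.
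\item The category of sheaves is hereditary and Hom-finite. The space $\Ext^1(F,F')$ is dual to $\Hom(F',F(\vec\omega))$, where $\vec\omega=\vec x-\vec y-\vec z$. The weight of $\vec\omega$ is
$$a=\frac12-\frac1N-\frac1n.$$
We write $\chi(F,F')=\dim_k\Hom(F,F')-\dim_k\Ext^1(F,F')$.
\item Let $D$ be a positive multiple of $2Nn$. The Grothendieck group $K_D$ of sheaves with weights in $\frac1D\ZZ$ is generated by the classes of $\cO(g,w)$ with $w\in\frac1D\ZZ$.
\end{enumerate}
Any two of $x,y,z$ generate the unit ideal on each chart, so their Koszul complex is an exact sequence of sheaves. In particular,
$$[\cO(l)]=[\cO(l-\vec x)]+[\cO(l-\vec y)]-[\cO(l-\vec x-\vec y)].$$
It follows that in (e) it suffices to take the weights $w$ below any given bound.
\end{ipg}

\section{Semistable models and the classification theorem}
\noindent
In this section, we attach a semistable vector bundle to every object of $\CM(R)$ and deduce Theorem \ref{thmA}. No condition on $N$ and $n$ is imposed before Theorem \ref{thm:classification}.

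\begin{ipg}\label{weights}
{\bf Weights.} Let $v$ be the valuation of $\oo$ with $v(\pi)=1$. Define a weight function on $R$ by
$$\nu\Big(\sum_{\varepsilon\in\{0,1\},\,b\geq0}c_{\varepsilon,b}\,x^\varepsilon y^b\Big)=\min_{\varepsilon,b}\Big(\frac{v(c_{\varepsilon,b})}n+\frac\varepsilon2+\frac bN\Big).$$
The ideals $R^w=\{r\mid\nu(r)\geq w\}$ form a complete multiplicative filtration. Its associated graded ring is $B$, with $z$ the initial form of $\pi$. Since $y$ and $z$ are nonzerodivisors in $B$, the function $\nu$ extends to $R[1/y]$, $R[1/\pi]$ and $R[1/y\pi]$. Denote the completions of these rings by $R_1$, $R_2$ and $R_{12}$. Then $\gr R_\alpha=B_\alpha$.

Let $A$ be $R$ or one of the rings $R_\alpha$. A \emph{weight function} on a $\GG$-graded $A$-module $E$ is a function $\nu$, infinite only at $0$, such that the sets $E^w=\{m\mid\nu(m)\geq w\}$ are graded subgroups with $A^uE^w\subseteq E^{u+w}$. We require its finite values to lie in $\frac1D\ZZ$ for some positive multiple $D$ of $2Nn$, called a \emph{denominator}. A finite homogeneous basis $(b_j)$ is \emph{orthogonal} if $\nu(\sum r_jb_j)=\min_j(\nu(r_j)+\nu(b_j))$ for all $r_j\in A$.

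Suppose that the initial forms of homogeneous elements $m_1,\dots,m_t$ generate $\gr E$. Since $A$ is complete, successive approximation gives
\begin{equation}\label{eq:good}
E^w=\sum_jA^{w-\nu(m_j)}m_j\quad\text{for all }w.
\end{equation}
If the initial forms are a basis of $\gr E$, then the $m_j$ are an orthogonal basis of $E$.
\end{ipg}

\begin{dfn}\label{dfn:normed}
A \emph{normed bundle} $E$ consists of a graded $R_{12}$-module $E_{12}$ with a weight function and, for $\alpha=1,2$, an $R_\alpha$-submodule $E_\alpha$ spanned by some orthogonal basis of $E_{12}$. We put $\Gamma(E)=E_1\cap E_2$. The modules $\gr E_\alpha$ form a vector bundle $\gr E$. We call $E$ \emph{balanced} if $\gr E$ is zero or semistable of slope $0$.

A morphism $V\to E$ is a degree-preserving $R_{12}$-linear map that sends $V_\alpha$ into $E_\alpha$ for each $\alpha$. No condition on weights is imposed. We write $\Hom^w(V,E)$ for the group of morphisms that raise weights by at least $w$. The twist $E(g,w)$ is obtained by subtracting $g$ from all degrees and $w$ from all weights.
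\end{dfn}

The modules $\Hom_{R_\alpha}(V_\alpha,E_\alpha)$ of maps of all degrees form a normed bundle $\cH$, with matrix units as orthogonal bases. One has $\gr\cH=\cH om(\gr V,\gr E)$, and $\Hom^w(V,E)$ is the part of $\Gamma(\cH)^w$ of degree $0\in\GG$.

\begin{lem}\label{lem:lift}
Let $E$ be a normed bundle, and assume that $H^1((\gr E)(g,u))=0$ for all $g\in\GG$ and $u\geq w'$. Then $E_1^{w'}\oplus E_2^{w'}\to E_{12}^{w'}$ is surjective. For $w\leq w'$, one has
$$\Gamma(E)^w/\Gamma(E)^{w'}\cong\Ker\big(E_1^w/E_1^{w'}\oplus E_2^w/E_2^{w'}\to E_{12}^w/E_{12}^{w'}\big).$$
\end{lem}

\begin{proof}
The first map is surjective on associated graded groups, hence surjective by completeness. The isomorphism then follows from the snake lemma.
\end{proof}

\begin{prp}\label{prp:equ}
\begin{enumerate}
\item The functor $\Gamma$ is an equivalence from the category of normed bundles to $\CM(R)$.
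\item If $0\to\Gamma(E')\to\Gamma(E)\to\Gamma(E'')$ is exact and the last map has cokernel of finite length, then $0\to E'_\alpha\to E_\alpha\to E''_\alpha\to0$ is exact for each $\alpha$.
\end{enumerate}
\end{prp}

\begin{proof}
(a) Put $M=\Gamma(E)$ and $F=\gr E$. Then $\gr M$ is a submodule of the finitely generated $B$-module $F_1\cap F_2$. By \ref{facts}(b) and Lemma \ref{lem:lift}, the two agree in large weights. Two things follow. First, each graded submodule of $M$ has finitely many generators satisfying \eqref{eq:good}. Second, $E_1$, $E_2$ and $E_{12}$ are the completions of $M[1/y]$, $M[1/\pi]$ and $M[1/y\pi]$, since the associated graded modules agree.

If $\pi m=ym'$ in $M$, then $m/y=m'/\pi$ lies in $E_1\cap E_2$. So $y,\pi$ is a regular sequence on $M$, and $M\in\CM(R)$.

By \eqref{eq:good}, an $R$-linear map $\Gamma(V)\to\Gamma(E)$ lowers weights by a bounded amount. The same bound holds after inverting $y$ or $\pi$, so the map extends uniquely to the completions. Hence $\Gamma$ is fully faithful.

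Now let $M\in\CM(R)$. The map $m\mapsto x\otimes m+1\otimes xm$ embeds $M$ in a twist of the free module $R\otimes_PM$. Give this free module an orthogonal basis of weight zero, and give $M$ the induced weight function. Then $\gr M$ is finitely generated and torsion-free over $B$, so it is free on each chart by \ref{facts}(a). By \ref{weights}, the completed localizations of $M$ form a normed bundle $E$.

The quotient $\gr\Gamma(E)/\gr M$ is finitely generated and killed by powers of $y$ and $z$, so it vanishes in large weights. Successive approximation gives $\Gamma(E)^w\subseteq M$ for $w\gg0$. Thus $M\subseteq\Gamma(E)$ is an inclusion of free $P$-modules with cokernel of finite length. Since $P$ has depth two, it is an equality.

(b) Apply \eqref{eq:good} to the three modules and to the images of the two maps. It shows that the injection changes weights by a bounded amount. It also gives a constant $c$ such that each $m''$ in the image of $\Gamma(E)$ has a preimage of weight at least $\nu(m'')-c$. After inverting $y$, $\pi$ or both, the sequence becomes short exact and these bounds persist. It therefore remains exact after completion.
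\end{proof}

A \emph{model} of $M\in\CM(R)$ is a normed bundle $E$ with $\Gamma(E)\cong M$. The next lemma produces new models from a given one.

\begin{lem}\label{lem:reweight}
Let $E$ be a normed bundle with denominator $D$. Let
$$0=F^{(0)}\subset F^{(1)}\subset\cdots\subset F^{(r)}=\gr E$$
be a filtration with torsion-free factors, and let $\varepsilon_1>\cdots>\varepsilon_r$ be rational numbers with $\varepsilon_1-\varepsilon_r\leq1/D$. Then $\Gamma(E)$ has a model $E'$ such that $\gr E'$ is an iterated extension of the bundles $(F^{(j)}/F^{(j-1)})(-\varepsilon_j)$.
\end{lem}

\begin{proof}
For $\alpha=1,2$, choose a homogeneous basis of $\gr E_\alpha$ adapted to the filtration, and lift it to an orthogonal basis of $E_\alpha$. Each basis is divided into $r$ blocks.

Consider either of the two transition matrices. Let $c$ be the coefficient of a vector $b'$ of block $j$ in the expansion of a vector $b$ of block $i$. Call $\nu(c)+\nu(b')-\nu(b)$ the \emph{excess} of $c$. The excess is nonnegative, and the entries of excess zero give the transition matrix of $\gr E$. For $j>i$ the excess is therefore positive, hence at least $1/D$.

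In both bases, raise the weights of the vectors in block $j$ by $\varepsilon_j$. The excess of $c$ changes by $\varepsilon_j-\varepsilon_i$, so it remains nonnegative. Thus the two reweighted bases define the same weight function on $E_{12}$. This gives a normed bundle $E'$ with the same underlying modules as $E$.

The excess is unchanged for $j=i$ and is now positive for $j<i$. So the transition matrix of $\gr E'$ is block triangular, with the same diagonal blocks as before.
\end{proof}

\begin{thm}\label{thm:balanced}
Every object of $\CM(R)$ has a balanced model.
\end{thm}

\begin{proof}
Take a nonzero model $E$ with denominator $D$. Let $\mu_1>\cdots>\mu_r$ be the slopes in the Harder--Narasimhan filtration $(F^{(j)})$ of $F=\gr E$.

If $\mu_1-\mu_r>1/D$, apply Lemma \ref{lem:reweight} to $0\subset F^{(1)}\subset F$ and the numbers $1/D>0$. The new model still has denominator $D$. Its associated bundle is an extension of $F^{(1)}(-1/D)$ and $F/F^{(1)}$. Hence its least slope is at least $\mu_r$, while its degree is at most $\deg F-1/D$. The degree of a bundle is bounded below by its rank times its least slope, so this step can be repeated only finitely often.

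We may therefore assume that $\mu_1-\mu_r\leq1/D$. Apply Lemma \ref{lem:reweight} to the whole Harder--Narasimhan filtration, with $\varepsilon_j=\mu_j$. The resulting bundle is an iterated extension of semistable bundles of slope $0$, and so it is semistable of slope $0$.
\end{proof}

\begin{lem}\label{lem:window}
Let $V$ and $E$ be balanced.
\begin{enumerate}
\item One has $\Hom(V,E)=\Hom^0(V,E)$.
\item One has $H^1(\cH om(\gr V,\gr E)(g,u))=0$ for all $g\in\GG$ and $u>a$.
\end{enumerate}
\end{lem}

\begin{proof}
A morphism of weight $w$ has a nonzero initial form $\gr V\to(\gr E)(w)$, so $w\geq0$ by \ref{facts}(c). The group in (b) is dual to $\Hom((\gr E)(g,u),(\gr V)(\vec\omega))$. This vanishes because the source is semistable of slope $u$ and the target is semistable of slope $a$.
\end{proof}

\begin{thm}\label{thm:classification}
Assume that $1/N+1/n\geq1/2$. Then the isomorphism classes of indecomposable objects of $\Sub^N(\Lambda)$ are in bijection with the indecomposable vector bundles on $\XX$, taken up to isomorphism and twist by $\ZZ\vec z$, with $N+1$ classes of line bundles omitted.
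\end{thm}

\begin{proof}
The assumption says that $a\leq0$. By Lemma \ref{lem:window}(a), $\gr$ is a functor from balanced normed bundles to semistable bundles of slope $0$. It is full by Lemma \ref{lem:window}(b) and Lemma \ref{lem:lift}, applied to $\cH$ with $w=0$ and $w'=1/D$. It is essentially surjective, because any entrywise homogeneous lift of a transition matrix over $B_{12}$ defines a normed bundle by \ref{weights}.

If an endomorphism $\varphi$ has positive weight, then $1+\varphi$ is invertible by completeness. So the functor reflects isomorphisms. It therefore induces a bijection on isomorphism classes that preserves direct sums.

Since $a\leq0$, facts \ref{facts}(c) and (d) show that every Harder--Narasimhan filtration splits. Hence indecomposable vector bundles are semistable. As $\LL\to\GG$ is onto, the indecomposable bundles of slope $0$ are precisely the twists $F(-\mu(F))$ of indecomposable bundles $F$ on $\XX$. Two such twists are isomorphic if and only if the bundles on $\XX$ differ by a twist in $\Ker(\LL\to\GG)=\ZZ\vec z$.

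By Proposition \ref{prp:equ} and Theorem \ref{thm:balanced}, these classes parametrize the indecomposable objects of $\CM(R)$. The free modules correspond to line bundles. Proposition \ref{prp:Psi} completes the proof.
\end{proof}

Explicitly, the chain belonging to a bundle $F$ on $\XX$ is $\Psi(E_1\cap E_2)$, where $E$ is given by any lift to $R_{12}$ of a transition matrix of $F$.

\section{Change of the uniserial ring}
\noindent
In the wild range, $\gr E$ need not determine a balanced normed bundle $E$. We show that a longer truncation does, and that it also determines the numerical invariants of the chain.

\begin{setup}\label{setup:two}
Put $e=\max\{1,\lfloor n/2-n/N\rfloor\}$ and $\delta=e/n$. Then $e\leq n$, and $\delta>\max\{0,a\}$. Let $\Lambda'=\oo'/(\pi')^n$ be a second ring as in the introduction, and fix an isomorphism $\oo/\pi^e\cong\oo'/(\pi')^e$. After changing the uniformizer $\pi'$, we may assume that this isomorphism sends the class of $\pi$ to the class of $\pi'$. Let $R'$ and $\Psi'$ be defined from $\oo'$. The two residue fields are identified, so we use the same ring $B$ for both.
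\end{setup}

\begin{lem}\label{lem:truncated}
There are identifications
$$R_\alpha^w/R_\alpha^{w+\delta}\cong(R'_\alpha)^w/(R'_\alpha)^{w+\delta}\qquad(w\in\QQ).$$
They are compatible with the $\GG$-gradings, with multiplication, with lowering $w$, with the maps between charts, and with the projections to $B_\alpha$.
\end{lem}

\begin{proof}
Comparing associated graded groups gives
$$R_\alpha^w/R_\alpha^{w+\delta}=\bigoplus_{\varepsilon,b}(\pi^{i}\oo/\pi^{j}\oo)\,x^\varepsilon y^b.$$
Here $\varepsilon\in\{0,1\}$, and $b$ runs through $\ZZ$, subject to $b\geq0$ if $\alpha=2$. The exponents are $i=\lceil n(w-\varepsilon/2-b/N)\rceil$ and $j=i+e$; if $\alpha=1$, each of them is replaced by its maximum with $0$.

In all cases $0\leq j-i\leq e$. Using the generator $\pi^ix^\varepsilon y^b$, identify each summand with the quotient of $\oo/\pi^e$ by $\pi^{j-i}$. In these coordinates, all the listed operations are expressed by the ring operations of $\oo/\pi^e$, nonnegative powers of $\pi$, and the relation $x^2=y^N-\pi^n$. The formulas are the same for $\oo'$.
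\end{proof}

\begin{ipg}\label{truncation}
{\bf Truncated bundles.} Choose orthogonal bases $(b_j)$ of $E_1$ and $(b'_l)$ of $E_2$ for a normed bundle $E$, and write $b_j=\sum_lc_{jl}b'_l$. Then $c_{jl}\in R_{12}^u$, where $u=\nu(b_j)-\nu(b_l')$. The \emph{truncation} of $E$ records the degrees and weights of the two bases, and the class of each $c_{jl}$ in $R_{12}^u/R_{12}^{u+\delta}$.

Let $\mathsf T$ be the following category. Its objects are the data of this form whose reduction to $B_{12}$ is the transition matrix of a semistable bundle of slope $0$, or of the zero bundle. A morphism is a pair of matrices over $R_1$ and $R_2$, homogeneous and truncated in the same way, that intertwines the truncated transition matrices. By Lemma \ref{lem:truncated}, the rings $\oo$ and $\oo'$ give the same category $\mathsf T$.

We call two balanced normed bundles over $R$ and $R'$ \emph{partners} if they have the same truncation for some choice of bases. The corresponding modules in $\CM(R)$ and $\CM(R')$ are then also called partners. Partner bundles have the same associated vector bundle. Partnership is compatible with direct sums and twists by $\GG$, and $R$ and $R'$ are partners.

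For arbitrary normed bundles $V$ and $E$, set
$$c_w(V,E)=\ell\big(\Hom(V,E)/\Hom^w(V,E)\big).$$
This number is finite by \ref{facts}(b).
\end{ipg}

\begin{prp}\label{prp:partners}
Partnership is a bijection between the isomorphism classes of objects of $\CM(R)$ and $\CM(R')$. Let $V$ and $E$ be balanced normed bundles with partners $V'$ and $E'$. Then $\End(E)/\rad\cong\End(E')/\rad$, and $c_w(V,E)=c_w(V',E')$ for all $w$.
\end{prp}

\begin{proof}
By Lemma \ref{lem:window}(a), truncation is a functor from balanced normed bundles with chosen bases to $\mathsf T$. Lifting the matrix entries shows that it is surjective on objects.

Since $\delta>a$, Lemma \ref{lem:window}(b) allows us to apply Lemma \ref{lem:lift} to $\cH$, with $w'=w+\delta$ for any $w\geq0$. Thus
\begin{equation}\label{eq:window}
\Hom^w(V,E)/\Hom^{w+\delta}(V,E)
\end{equation}
is the kernel, in degree $0\in\GG$, of the map
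$$\cH_1^w/\cH_1^{w+\delta}\oplus\cH_2^w/\cH_2^{w+\delta}\to\cH_{12}^w/\cH_{12}^{w+\delta}.$$

For $w=0$, this says that truncation is full, with kernel $\Hom^\delta$. The kernel lies in the radical, since $1+\varphi$ is invertible whenever $\varphi$ has positive weight. Hence truncation is bijective on isomorphism classes and preserves endomorphism rings modulo their radicals. Proposition \ref{prp:equ} and Theorem \ref{thm:balanced} now give the bijection for modules.

For general $w\geq0$, the displayed map depends only on the truncations of $V$ and $E$. So does the image of \eqref{eq:window} in $\gr^w\cH_{12}$, and this image is $\gr^w\Hom(V,E)$. There are no morphisms of negative weight, so summing dimensions gives the last assertion.
\end{proof}

We next express lengths of cokernels in terms of the numbers $c_w$. The correction term depends on $V$ only through a class in a Grothendieck group.

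\begin{lem}\label{lem:euler}
Let $C=(0\to E^{(2)}\to E^{(1)}\to E^{(0)}\to0)$ be a complex of normed bundles with denominator $D$. Assume that its maps have nonnegative weight and that it is exact on each chart. Then there is a class $\kappa\in K_D$ with the following property. For each normed bundle $V$ with denominator $D$ and all sufficiently large $w\in\frac1D\ZZ$, one has
\begin{multline*}
\ell\big(\Coker(\Hom(V,E^{(1)})\to\Hom(V,E^{(0)}))\big)\\
=\sum_{j=0}^2(-1)^jc_w(V,E^{(j)})+\chi\big((\gr V)(-w),\kappa\big).
\end{multline*}
If $\gr C$ is exact, then exactness on the charts is automatic, and one can take $\kappa=0$.
\end{lem}

\begin{proof}
For a filtered object $U$, write $\widetilde U=\bigoplus_{w\in\frac1D\ZZ}U^w$. Let $s\in\widetilde R_\alpha$ be the element $1\in R_\alpha^{-1/D}$. Then $s$ is a nonzerodivisor, and $\widetilde R_\alpha/s=B_\alpha$. Filtering by powers of $s$ shows that each $\widetilde R_\alpha/s^m$ is noetherian. It also shows that $\widetilde R_{12}/s^m$ is a localization of both $\widetilde R_1/s^m$ and $\widetilde R_2/s^m$.

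The terms of $\widetilde C_\alpha$ are free of finite rank over $\widetilde R_\alpha$. The complex $C_\alpha$ is split exact, and a contracting homotopy lowers weights by at most $m/D$ for some $m>0$. Hence $s^m$ kills the modules $T_{j,\alpha}=H_j(\widetilde C_\alpha)$. The long exact sequences for multiplication by $s^m$ and $s^{2m}$ then give
$$T_{j,\alpha}\cong\operatorname{Im}\big(H_j(\widetilde C_\alpha/s^{2m})\to H_j(\widetilde C_\alpha/s^m)\big).$$
So these modules are finitely generated and compatible with localization. The quotients $s^iT_{j,\alpha}/s^{i+1}T_{j,\alpha}$ therefore form sheaves in the sense of \ref{sheaves}. Define
$$\kappa=\sum_{i,j}(-1)^j[s^iT_j/s^{i+1}T_j].$$

Let $\cH$ be the complex of normed bundles obtained by taking maps from $V$ to the terms of $C$. Let $Z^w$ be the total complex of $\cH_1^w\oplus\cH_2^w\to\cH_{12}^w$, in degree $0\in\GG$. Since $\widetilde V_\alpha$ is free, the homology of $\cH_\alpha^w$ is the weight $w$ part of $\Hom_{\widetilde R_\alpha}(\widetilde V_\alpha,T_{j,\alpha})$. Filtering $T_j$ by powers of $s$ and using \ref{facts}(b), we find that $Z^w$ has homology of finite length, with Euler characteristic $\chi((\gr V)(-w),\kappa)$.

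For $w\gg0$, Lemma \ref{lem:lift} shows that $\Hom^w(V,C)\to Z^w$ is a quasi-isomorphism. The only homology of $\Hom(V,C)$ is the cokernel in the statement. The formula follows from additivity of the Euler characteristic for the subcomplex $\Hom^w(V,C)\subseteq\Hom(V,C)$.

If $\gr C$ is exact, then every $C_\alpha^w$ is exact by successive approximation, so all $T_j$ vanish.
\end{proof}

\begin{lem}\label{lem:koszul}
Let $M\in\CM(R)$ and $M'\in\CM(R')$ be partners. Let $I$ be one of the ideals $(x,y)$, $(x,\pi)$ and $(y,\pi)$, and let $I'$ be the corresponding ideal of $R'$. Then $\ell((M/IM)_g)=\ell((M'/I'M')_g)$ for all $g\in\GG$.
\end{lem}

\begin{proof}
Let $E$ and $E'$ be partner models. Let $l$ and $l'$ be the degrees in $\GG\times\QQ$ of the initial forms of the two generators of $I$. The Koszul complex
$$0\to E(-l-l')\to E(-l)\oplus E(-l')\to E\to0$$
has an exact associated graded complex. Apply Lemma \ref{lem:euler} with $\kappa=0$, taking for $V$ a balanced model of $R(-g)$. The cokernel in the lemma is $(M/IM)_g$. Since
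$$c_w(V,E(h,u))=c_{w+u}(V,E(h,0)),$$
Proposition \ref{prp:partners} shows that the right-hand side of the formula is the same for $E'$.
\end{proof}

\begin{prp}\label{prp:cokernels}
Let
$$0\to K\to Q\to M\qquad\text{and}\qquad0\to K'\to Q'\to M'$$
be exact sequences with terms in $\CM(R)$ and $\CM(R')$, respectively. Assume that corresponding terms are partners. Assume also that the cokernels of the last maps have the same finite length in each degree of $\GG$. Then, for all partners $U\in\CM(R)$ and $U'\in\CM(R')$, the cokernels of
$$\Hom(U,Q)\to\Hom(U,M)\qquad\text{and}\qquad\Hom(U',Q')\to\Hom(U',M')$$
have the same length.
\end{prp}

\begin{proof}
Choose partner models of all the modules, with a common denominator $D$. By Lemma \ref{lem:window}(a) and Proposition \ref{prp:equ}(b), Lemma \ref{lem:euler} applies to both sequences. Let $\kappa$ and $\kappa'$ be the resulting classes in $K_D$.

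Let $V$ and $V'$ be any partner bundles with denominator $D$. By Proposition \ref{prp:partners}, the lengths of the two cokernels formed with $V$ and $V'$ differ by
\begin{equation}\label{eq:difference}
\chi\big((\gr V)(-w),\kappa-\kappa'\big)\qquad(w\gg0).
\end{equation}
For the models of $R(g)$ and $R'(g)$ with a basis of weight zero, this difference vanishes by assumption. Hence $\chi(\cO(g,-w),\kappa-\kappa')=0$ for all $g\in\GG$ and all large $w\in\frac1D\ZZ$. These line bundles generate $K_D$ by \ref{facts}, so \eqref{eq:difference} vanishes for every $V$.
\end{proof}

We can now prove Theorem \ref{thmB}, in a slightly more precise form.

\begin{thm}\label{thm:comparison}
In Setup \ref{setup:two}, there is a bijection $X\mapsto X'$ between the isomorphism classes of objects of $\Sub^N(\Lambda)$ and $\Sub^N(\Lambda')$ with the following properties.
\begin{enumerate}
\item It preserves direct sums and projectivity, and $\End(X)/\rad\cong\End(X')/\rad$.
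\item For all $X$ and $Y$, one has
$$\ell(\Hom(X,Y))=\ell(\Hom(X',Y'))\quad\text{and}\quad\ell(\sHom(X,Y))=\ell(\sHom(X',Y')).$$
\item The chains $X$ and $X'$ have the same type.
\item If $0\to X\to Y\to Z\to0$ is an almost split sequence, then there is an almost split sequence $0\to X'\to Y'\to Z'\to0$.
\end{enumerate}
\end{thm}

\begin{proof}
Send $\Psi(M)$ to $\Psi'(M')$, where $M'$ is the partner of $M$. Partnership preserves direct sums and matches $R(g)$ with $R'(g)$. So Propositions \ref{prp:Psi} and \ref{prp:partners} show that this is a well-defined bijection satisfying (a).

(b) Write $X=\Psi(U)$ and $Y=\Psi(M)$, and consider the sequences \eqref{eq:approx} for $M$ and $M'$. The degrees of a $P$-basis of $M_\od$ are read off from $M/(y,\pi)M$. Moreover,
\begin{equation}\label{eq:invariants}
\rank_\oo L(M)_0=\ell\big((M/(x,\pi)M)_{(0,0)}\big),\qquad Y_i/Y_{i-1}\cong(M/(x,y)M)_{(0,i)}
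\end{equation}
for $0<i<N$. By Lemma \ref{lem:koszul}, the free modules in the two sequences are partners, and $\ell(Y_i)=\ell(Y'_i)$ for all $i$. Thus Proposition \ref{prp:cokernels} applies. By Proposition \ref{prp:Psi}, the cokernel of $\Hom(U,\rho)$ is $\Hom(X,Y)$. This proves the first equality.

For the second equality, use the exact sequence
$$0\to M(-\deg x)\to R\otimes_PM\to M\to0.$$
Its first map sends $m$ to $\pm(x\otimes m-1\otimes xm)$, with the sign given by the parity of $m$. Its terms are partners of the corresponding terms for $M'$, so Proposition \ref{prp:cokernels} applies again. The cokernel is now $\Hom(U,M)$ modulo the maps that factor through free modules. By Proposition \ref{prp:Psi}, this is $\sHom(X,Y)$.

(c) Call a chain \emph{cyclic} if its largest term is cyclic. Such a chain is determined by the lengths of its terms, and it has the form $\Psi(M)$ with $\rank_\oo L(M)_0=1$. By \eqref{eq:invariants} and Lemma \ref{lem:koszul}, the bijection sends it to the cyclic chain with the same lengths.

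Fix $0\leq i<j<N$ and $0\leq r\leq n$. Let $T$ be the cyclic chain with
$$T_l=0\ \text{ for }l\leq i,\qquad T_l=\pi^{n-r}\Lambda\ \text{ for }i<l\leq j,\qquad T_l=\Lambda\ \text{ for }l>j.$$
A morphism $X\to T$ is a linear map $X_{N-1}\to\Lambda$ that vanishes on $X_i+\pi^rX_j$. As $\Lambda$ is self-injective,
$$\ell(\Hom(X,T))=\ell(X_{N-1})-\ell(X_i)-\ell(\pi^r(X_j/X_i)).$$
By (b), all the numbers $\ell(\pi^r(X_j/X_i))$ are preserved, and they determine the type.

(d) Both categories have almost split sequences; see \cite{XZZ}. By (a), $X'$ is indecomposable and not projective-injective. So there is an almost split sequence $0\to X'\to Y''\to Z''\to0$.

For indecomposable $T$, the number
$$\ell(\Hom(X,T))-\ell(\Hom(Y,T))+\ell(\Hom(Z,T))$$
equals $\ell(\End(X)/\rad)$ if $T\cong X$, and is zero otherwise. The same holds for the sequence starting at $X'$. By (a) and (b), the groups of maps from $Y''\oplus Z'$ and from $Y'\oplus Z''$ to any chain have the same length.

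In a full additive subcategory of finite length modules over an artin algebra that is closed under kernels, these lengths determine an object up to isomorphism; see Bongartz \cite{Bo}. Hence $Y''\oplus Z'\cong Y'\oplus Z''$.

An endomorphism of $Z$ factors through its image, which is again a chain. So it cannot be irreducible, and $Z$ is not a summand of $Y$. The Krull--Schmidt property now gives $Z'\cong Z''$ and $Y'\cong Y''$.
\end{proof}

\section{Applications to subgroups and N-complexes}
\noindent
The equality $e=1$ is equivalent to $n/2-n/N<2$, that is, to $(N-2)(n-4)<8$. In this range, Theorem \ref{thm:comparison} compares any $\Lambda$ with $k[z]/(z^n)$. We begin with Birkhoff's original setting.

\begin{cor}\label{cor:Birkhoff}
Let $p$ be a prime and $n\leq11$. There is a bijection between the isomorphism classes of
\begin{itemize}
\item pairs $(G,H)$, where $G$ is a finite abelian group with $p^nG=0$ and $H$ is a subgroup, and
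\item triples $(V,U,T)$, where $V$ is a finite-dimensional $\FF_p$-vector space, $T$ is an operator on $V$ with $T^n=0$, and $U$ is a $T$-invariant subspace.
\end{itemize}
It matches the partitions of $G$, $H$ and $G/H$ with the Jordan types of $T$ on $V$, $U$ and $V/U$. It preserves direct sums, the terms of almost split sequences and the orders of automorphism groups.
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:comparison} with $N=3$. The order of the unit group of a finite ring is determined by the order of the ring and by its quotient modulo the radical. So the last assertion follows from parts (a) and (b).
\end{proof}

\begin{rmk}
For $n=6$, Corollary \ref{cor:Birkhoff} carries the classification in \cite{RS08} over to abelian groups, with the same partitions and almost split sequences. For example, the bound $|\dim V-2\dim U|\leq6$ proved there for indecomposable triples becomes
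$$p^{-6}\leq|G|/|H|^2\leq p^6$$
for every indecomposable pair $(G,H)$ with $p^6G=0$.
\end{rmk}

\begin{thm}\label{thm:N-complexes}
In Setup \ref{setup:two}, there is a bijection between the isomorphism classes of objects of $K^N_{\mathrm{tac}}(\mathsf{prj}\,\Lambda)$ and $K^N_{\mathrm{tac}}(\mathsf{prj}\,\Lambda')$ which preserves direct sums and the lengths of all morphism groups.
\end{thm}

\begin{proof}
Projective $\Lambda$-modules are injective, so every $N$-acyclic $N$-complex of projectives is totally $N$-acyclic. By \cite[Theorem 4.12]{BM}, applied to the Gorenstein abelian category $\mathsf{mod}\,\Lambda$, taking generalized cycles gives an equivalence
$$K^N_{\mathrm{tac}}(\mathsf{prj}\,\Lambda)\simeq\stab^N(\mathsf{mod}\,\Lambda).$$
The same holds for $\Lambda'$. Isomorphism classes in the stable category correspond to chains without projective summands. The assertion now follows from parts (a) and (b) of Theorem \ref{thm:comparison}.
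\end{proof}

\begin{rmk}\label{rmk:not-equivalent}
Let $n\geq4$, and let $X$ be the chain over $\ZZ/p^n$ whose only nonzero term is $X_{N-1}=\ZZ/p^2$. Every composite $\ZZ/p^2\to\ZZ/p^n\to\ZZ/p^2$ is zero, so $\sHom(X,X)\cong\ZZ/p^2$. Thus $K^N_{\mathrm{tac}}(\mathsf{prj}\,\ZZ/p^n)$ is not equivalent to any $\FF_p$-linear category.
\end{rmk}

We close by showing that equality of the residue fields is not sufficient for arbitrary $N$ and $n$. The example uses von Staudt's construction of addition.

\begin{exa}\label{exa:fails}
For each prime $p$, there are $N$ and $n$ such that some type occurs in $\Sub^N(\ZZ/p^n)$ and does not occur in $\Sub^N(\FF_p[z]/(z^n))$.

Call the free direct summands of $(\oo/\pi^2)^3$ of ranks one and two \emph{points} and \emph{lines}. Two points that are distinct modulo $\pi$ lie on a unique line, their join. Two lines that are distinct modulo $\pi$ contain a unique common point, their meet.

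Start with the frame $[1:0:0]$, $[0:1:0]$, $[0:0:1]$, $[1:1:1]$ and its six joins. One meet gives $[1:1:0]$. Now perform the following steps for $j=0,\dots,p-1$.
\begin{itemize}
\item Join $[j:0:1]$ to $[1:1:0]$, and meet the result with the line through $[1:1:1]$ and $[1:0:0]$. This gives $[j+1:1:1]$.
\item Join this point to $[0:1:0]$, and meet the result with the line through $[0:0:1]$ and $[1:0:0]$. This gives $[j+1:0:1]$.
\end{itemize}
Every step involves two points or two lines that are distinct modulo $\pi$. The final point $[p:0:1]$ equals $[0:0:1]$ if and only if $p=0$ in $\oo/\pi^2$.

Take $\oo=\ZZ_p$, and let $C_1,\dots,C_t\subseteq\oo^3$ be the preimages of all these points and lines. Put $L_0=\oo^3$ and $L_j=p^{-2j}C_j$. These lattices increase with $j$, so the groups $L_j/L_0$ form a chain with $N=t+1$ and $n=2t$.

Suppose that a chain of the same type exists over $\FF_p[z]/(z^n)$. Its largest term is generated by three elements, so it comes from lattices $L'_0\subseteq\cdots\subseteq L'_t$ of rank three over $\FF_p[[z]]$. The type determines the elementary divisors of every pair of these lattices. Hence the lattices $z^{2j}L'_j$ define points and lines in $L'_0/z^2L'_0$. They have the same equalities and incidences as those given by the $C_j$, both before and after reduction modulo the uniformizer.

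Choose coordinates in which the first four points form the standard frame. Uniqueness of joins and meets forces the final point to be $[p:0:1]=[0:0:1]$. Over $\ZZ/p^2$ these two points are different, which is a contradiction.
\end{exa}

\end{document}
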